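\documentclass[11pt,reqno,a4paper,oneside]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{step}{Step}[subsection]
\renewcommand{\thestep}{\arabic{step}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ini}{\mathrm{in}}
\DeclareMathOperator{\divr}{div}
\DeclareMathOperator{\Imag}{Im}

\title[Optimal scalar regularity via nested shear pulses]
      {Scalar anomalous dissipation and optimal regularity via nested shear pulses}
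\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short, self-contained proof of a theorem of Burczak, Sz\'ekelyhidi and Wu.
Whenever $\beta_0+2\alpha_0<1$, there are a divergence-free field in $C^{\beta_0}_{x,t}$ and
diffusivities $\kappa_q\searrow0$ along which passive scalars dissipate anomalously on every
interval $[0,T]$, while staying bounded in $C^0_tC^{\alpha_0}_x$. Our field is a single sinusoidal
shear at each instant. This makes the solution operator over suitable time intervals a Fourier
multiplier, up to a negligible error, and the H\"older bound then follows from the maximum
principle. No correctors or flow maps are needed. The proof also removes the restriction
$\beta_0<1/3$ and allows rougher initial data.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A passive scalar with diffusivity $\kappa>0$, carried by a bounded divergence-free field $u$ on
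$\T^2=\R^2/\Z^2$, evolves according to
\begin{equation}\label{e:ade}
  \partial_t\rho+u\cdot\nabla\rho=\kappa\Delta\rho\quad\text{in }\T^2\times(0,1],
  \qquad \rho(\cdot,0)=\rho_\ini .
\end{equation}
For $\rho_\ini\in L^2$ there is exactly one solution in $C^0_tL^2_x\cap L^2_tH^1_x$. It conserves
its mean, and
\begin{equation}\label{e:energy}
  \kappa\int_0^T\|\nabla\rho\|_{L^2}^2\,dt
  =\frac12\|\rho_\ini\|_{L^2}^2-\frac12\|\rho(T)\|_{L^2}^2\qquad\text{for }T\in[0,1].
\end{equation}
We ask how regular $\rho$ can remain as $\kappa\to0$ if this quantity does not tend to zero.

\subsection{Main result}

\begin{theorem}\label{t:main}
Let $\alpha_0,\beta_0>0$ satisfy $2\alpha_0+\beta_0<1$. There are a divergence-free field
$u\in C^{\beta_0}(\T^2\times[0,1])$ and a sequence $\kappa_q\searrow0$ for which the solutions
$\rho_q$ of \eqref{e:ade} with $\kappa=\kappa_q$ have the following properties. For every
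$T\in(0,1]$ and every zero-mean $\rho_\ini\in L^2(\T^2)$, the limit below exists and
\begin{equation}\label{e:main:diss}
  \lim_{q\to\infty}\kappa_q\int_0^T\|\nabla\rho_q\|_{L^2}^2\,dt\ge c_0\|\rho_\ini\|_{L^2}^2 .
\end{equation}
For every $\rho_\ini\in C^{\alpha_0}(\T^2)$,
\begin{equation}\label{e:main:hold}
  \sup_{q}\sup_{t\in[0,1]}\|\rho_q(t)\|_{C^{\alpha_0}}\le c_1\|\rho_\ini\|_{C^{\alpha_0}} .
\end{equation}
The constants $c_0=c_0(u,T)>0$ and $c_1=c_1(u)$ do not depend on the datum.
\end{theorem}

This contains the main result of Burczak, Sz\'ekelyhidi and Wu \cite[Theorem 1.1]{BSW}. There
$\beta_0<1/3$, the datum in \eqref{e:main:diss} lies in $H^s$ with $s>(1+\beta_0)/2$, and $c_0$ may
also depend on $\|\rho_\ini\|_{L^2}/\|\nabla^s\rho_\ini\|_{L^2}$. The right side of
\eqref{e:main:hold} is there $c_1\|\rho_\ini\|_{H^{1+\alpha'}}$ with $\alpha'>\alpha_0$. That
version follows from ours by the Sobolev embedding
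$\|f\|_{C^{\alpha_0}}\le C(\alpha_0)\|f\|_{H^{1+\alpha_0}}\le C(\alpha_0)\|f\|_{H^{1+\alpha'}}$.

\subsection{Context}

\subsubsection{Optimal regularity}
The scaling theory of Obukhov and Corrsin \cite{Obu,Cor} singles out the line
$2\alpha_0+\beta_0=1$. Above it, a bound such as \eqref{e:main:hold} excludes anomalous
dissipation, see \cite{DEIJ}. Below it, Colombo, Crippa and Sorella \cite{CCS} and Elgindi and Liss
\cite{EL} constructed dissipating examples whose H\"older bounds hold in a time-integrated sense.
Armstrong and Vicol \cite{AV} obtained anomalous dissipation by iterated homogenization, and
conjectured that a bound uniform in time holds as well. This was established in \cite{BSW} by
means of corrector expansions of very high order.

\subsubsection{Related works}
Hess-Childs and Rowan \cite{HCR1,HCR2} built fields in $L^\infty_tC^{\beta_0}_x$, for any
$\beta_0<1$, which dissipate all of the variance as $\kappa\to0$. The scalars in \cite{HCR2} gain
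some Sobolev regularity, but they are spatially intermittent and not uniformly H\"older continuous.
For a random kinematic model, Fefferman and Mayboroda \cite{FM} proved anomalous dissipation, and De
Lellis \cite{DL} reached the Obukhov--Corrsin exponent in $L^2_tH^\gamma_x$, in expectation. Liss,
Luan and Tan \cite{LLT} follow Fourier mass through alternating shears to obtain anomalous
dissipation for every concave non-Osgood modulus. None of these results gives
\eqref{e:main:hold}, and we use no result from any of the papers above.

\subsection{Challenges and main ideas}
In \cite{AV,BSW} all scales act simultaneously. Each scale then has to be transported by the
coarser ones, which destroys its periodicity, and much of \cite{BSW} is spent recovering
periodicity to high order. We let only one scale act at a time.

The unit of the construction is a time interval of length $\tau_q$, called a \emph{$q$-block},
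whose task is to erase all frequencies above $\lambda_q/8$. A $(q-1)$-block consists of $2N_q$
shear \emph{pulses} of frequency $\lambda_q$, each placed between two $q$-blocks. Heuristically, a
$q$-block randomizes the position of a particle modulo $\lambda_q^{-1}$, so the next pulse moves it
by an independent step of size $a_q$. If $N_q^{1/2}a_q$ is slightly larger than
$\lambda_{q-1}^{-1}$, the resulting random walk performs the task of the $(q-1)$-block. Two
observations turn this picture into a proof.

\subsubsection{Homogenization without correctors}
A pulse of frequency $\lambda_q$ couples two Fourier modes only if they differ by an element of
$\lambda_q\Z^2$. Between two projections onto frequencies at most $\lambda_q/8$, it is therefore
\emph{exactly} a Fourier multiplier. By induction from fine to coarse scales, every block is a
multiplier up to a negligible error. We never approximate this multiplier by a heat semigroup, and
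so no expansion is needed.

\subsubsection{Difference quotients on the period lattice}
During a $q$-block the equation commutes with translations by $\lambda_{q+1}^{-1}\Z^2$. Hence
difference quotients at that spacing obey the maximum principle. At the end of a $q$-block the
scalar is almost band-limited, so its gradient is controlled by difference quotients at spacing
$\lambda_q^{-1}$. At any time, at most one pulse of level $q$ or lower has acted since the last
$q$-block ended. Passing from one spacing to the next therefore costs a single factor
$a_q\lambda_q\approx(\lambda_q/\lambda_{q-1})^{(1+\beta)/2}$, where $\beta$ is the regularity of
the field. This is the Obukhov--Corrsin exponent.

\subsubsection{Origin of the ingredients}
The hierarchy of alternating sinusoidal shears, with each scale supplying the diffusivity for the
next coarser one along a tuned sequence of $\kappa$, is the idea of \cite{AV}. The need for errors
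smaller than any power of the scale is a central point of \cite{BSW}. Running different scales at
different times is familiar from the mixing-based constructions \cite{DEIJ,CCS,HCR1,HCR2}.
Alternating sine shears, and the Bessel factor obtained by averaging them, are classical
\cite{Pie,RW}. The first observation is an elementary form of Bloch-wave homogenization \cite{CV}.
Differences along the period lattice are an established tool in periodic regularity theory
\cite{MS,AKS}. What we add is the nested schedule under which these tools suffice.

\begin{remark}
Our field differs from those of \cite{AV,BSW}, and we prove nothing about theirs. It is smooth
during each pulse, so the dissipation anomaly is carried by a Cantor-like set of times that meets
every $(0,T]$. The homogeneity in space and time proposed as a further goal in \cite{BSW} is not
part of the theorem, and our field does not have it.
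\end{remark}

\subsection{Notations}\label{ss:notation}
For $k\in\R^2$ we put $|k|=\max(|k_1|,|k_2|)$, and likewise
$\|\nabla f\|_\infty=\max_i\|\partial_if\|_\infty$. The unit vectors are $\be_1,\be_2$. We write
$\chi_k(x)=e^{2\pi\ii k\cdot x}$ for $k\in\Z^2$, and $\mathcal T_hf=f(\cdot+h)$. Functions may be
complex-valued.

For a linear operator $A$, let $\|A\|$ be the larger of its operator norms on $L^2(\T^2)$ and on
$C(\T^2)$. We call $A$ a \emph{contraction} if $\|A\|\le1$. By \eqref{e:energy} and the maximum
principle, solution operators of \eqref{e:ade} with smooth $u$ are contractions. A
\emph{multiplier} $K$ is given by $K\chi_k=\widehat K(k)\chi_k$, and it satisfies
$\|K\|\le\sum_k|\widehat K(k)|$.

The projection onto the modes $|k|\le D$ is $\Pi_D$, and functions in its range are said to have
\emph{degree at most $D$}. For such $g$, Bernstein's inequality \cite[Chapter X]{Zyg} states that
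\begin{equation}\label{e:bernstein}
  \|\partial_ig\|_\infty\le2\pi D\|g\|_\infty .
\end{equation}

Constants $C,c>0$ may change from line to line. They depend only on $\alpha_0,\beta_0$ and on the
choices of $\beta,\gamma,\eta$ made in Section \ref{s:field}.

\section{The vector field}\label{s:field}

\subsection{Parameters}
Since $2\alpha_0+\beta_0<1$, we can fix $\beta$ and $\gamma$ with
\begin{equation}\label{e:exponents}
  \beta_0<\beta,\qquad\frac{1+\beta}2<\gamma<1-\alpha_0 .
\end{equation}
In particular $0<\beta<1$. Let $\lambda_0=\tau_0=1$, and for $q\ge1$ define
\begin{equation}\label{e:parameters}
\begin{aligned}
  \lambda_q&=2^{q^2}, &\qquad N_q&=\big\lceil4^{(1-\beta)q}\big\rceil,
  &\qquad \tau_q&=\frac{\tau_{q-1}}{6N_q},\\
  M_q&=\frac{2^{-q}}{\tau_q}, & a_q&=\frac{q^3}{\lambda_{q-1}N_q^{1/2}},
  & \nu_q&=\frac{q^3}{\tau_q\lambda_q^2}.
\end{aligned}
\end{equation}
Then $M_q=\prod_{j\le q}3N_j$ is an integer, and $\lambda_q$ divides $\lambda_{q+1}$. Since
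$\prod_{j\le q}N_j=2^{(1-\beta)q^2+O(q)}$, we have, as $q\to\infty$,
\begin{equation}\label{e:asymptotics}
  \lambda_{q\pm1}=\lambda_q^{1+o(1)},\qquad
  \tau_q^{-1}=\lambda_q^{1-\beta+o(1)},\qquad
  M_q=\lambda_q^{1-\beta+o(1)},\qquad
  a_q=\lambda_q^{-1+o(1)} .
\end{equation}
The ratio $\nu_q/\nu_{q-1}=(\frac q{q-1})^3\,6N_q\,4^{1-2q}$ tends to zero. Thus $\nu_q$ eventually
decreases to zero, and
\begin{equation}\label{e:monotone}
  \nu_{q'}\le C\nu_q\qquad\text{whenever }q'\ge q .
\end{equation}
Finally, $a_j\lambda_j\le\frac12j^32^{(1+\beta)j}$, and so
\begin{equation}\label{e:Aq}
  1+2\pi a_j\lambda_j\le A_q:=4q^32^{(1+\beta)q}\qquad\text{for }j\le q .
\end{equation}
We will often use that every fixed power of $\lambda_{q+1}=2^{(q+1)^2}$ can be absorbed into a
bound $Ce^{-cq^3}$ by changing $C$ and $c$.

\subsection{Blocks and pulses}
For $q\ge1$, cut $J_q=[2^{-q},2^{1-q}]$ into $M_q$ intervals of length $\tau_q$, and call them
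\emph{$q$-blocks}. Recursively for $q\ge2$, cut every $(q-1)$-block into $6N_q$ intervals of length
$\tau_q$. Label them from left to right by $N_q$ repetitions of the pattern
\begin{equation}\label{e:pattern}
  \mathsf B\ \ \mathsf S_1\ \ \mathsf B\ \ \mathsf B\ \ \mathsf S_2\ \ \mathsf B .
\end{equation}
The intervals labelled $\mathsf B$ are also called $q$-blocks. Those labelled $\mathsf S_i$ are the
\emph{pulses of level $q$ and direction $i$}. They are not subdivided further. Distinct pulses have
disjoint interiors, and there are finitely many of each level.

\subsection{Construction of the vector field}\label{ss:construction}
Fix $\eta\in C_c^\infty((0,1))$ with $\eta\ge0$ and $\int\eta=1$. On a pulse $[t_0,t_0+\tau_q]$ of
level $q$ and direction $i$, set
\begin{equation}\label{e:wq}
  w_q(x,t)=\frac{a_q}{\tau_q}\,\eta\Big(\frac{t-t_0}{\tau_q}\Big)\sin(2\pi\lambda_qx_{3-i})\,\be_i .
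\end{equation}
At all other times set $w_q=0$. Each $w_q$ is smooth and divergence-free. Define
\[
  u_m=\sum_{q=2}^mw_q,\qquad u=\sum_{q=2}^\infty w_q .
\]
By \eqref{e:asymptotics}, $\|w_q\|_\infty\le\lambda_q^{-\beta+o(1)}$ and
$\|\nabla_{x,t}w_q\|_\infty\le C(\lambda_q+\tau_q^{-1})a_q/\tau_q\le\lambda_q^{1-\beta+o(1)}$.
Interpolation gives $\|w_q\|_{C^{\beta_0}_{x,t}}\le\lambda_q^{\beta_0-\beta+o(1)}$, which is
summable. Hence
\begin{equation}\label{e:uHolder}
  u_m\to u\quad\text{in }C^{\beta_0}(\T^2\times[0,1]),\qquad\divr u=0 .
\end{equation}
We record two properties of the schedule.
\begin{itemize}
\item[(F1)] All $q$-blocks carry the same field, up to a shift in time. On a $q$-block, and on
$[0,2^{1-q}]$, we have $w_j=0$ for $j\le q$.
\item[(F2)] The interval $[2^{-q},1]$ is tiled by $q$-blocks and pulses of level at most $q$. Each
of these pulses lies between two $q$-blocks.
\end{itemize}
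Property (F1) is immediate from the construction. Property (F2) follows by induction on $q$,
because \eqref{e:pattern} begins and ends with $\mathsf B$ and has no two adjacent pulses.

\section{Analysis of a single pulse}

For a contraction $S$, define
\[
  \overline S=\int_{\T^2}\mathcal T_{-z}\,S\,\mathcal T_z\,dz .
\]
This is again a contraction. Applying it to $\chi_k$ shows that it is the multiplier with symbol
$\langle S\chi_k,\chi_k\rangle$, that is, the diagonal part of $S$ in the Fourier basis.

\begin{lemma}\label{l:pulse}
Let $\kappa,\tau>0$, $\lambda\in\N$ and $i\in\{1,2\}$. Let $U\ge0$ be smooth on $[0,\tau]$ with
$\int_0^\tau U=a$. Denote by $S(t)$ the solution operator of \eqref{e:ade} from time $0$ to time
$t$ for the field $U(t)\sin(2\pi\lambda x_{3-i})\be_i$. Put $S=S(\tau)$ and
$\sigma(k)=\langle S\chi_k,\chi_k\rangle$. Then
\begin{align}
  \|\nabla S(t)f\|_\infty&\le(1+2\pi a\lambda)\|\nabla f\|_\infty\qquad\text{for }0\le t\le\tau,
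     \label{e:pulse:lip}\\
  \Pi_{\lambda/8}\,(S-\overline S)\,\Pi_{\lambda/8}&=0,\label{e:pulse:diag}\\
  |\sigma(k)|&\le\exp\Big(-4\pi^2\kappa\tau k_i^2-c\,\frac{\min(1,a^2k_i^2)}{1+\kappa\tau\lambda^2}\Big),
     \label{e:pulse:symbol}
\end{align}
where $c>0$ is an absolute constant.
\end{lemma}

\begin{proof}
By symmetry take $i=1$. The operator $S$ commutes with $\mathcal T_h$ for $h\in\lambda^{-1}\Z^2$.
Hence $\langle S\chi_k,\chi_l\rangle=0$ unless $k-l\in\lambda\Z^2$. If $|k|,|l|\le\lambda/8$, this
condition forces $k=l$, which proves \eqref{e:pulse:diag}.

Let $W=(W^1,W^2)$ be a Brownian motion with generator $\kappa\Delta$. The backward stochastic
characteristics of a shear can be integrated explicitly, and the Feynman--Kac formula
\cite[Section 5.7]{KS} reads
\begin{equation}\label{e:FK}
  S(t)f(x)=\E f\Big(x+W_t-\Imag\big(Z_te^{2\pi\ii\lambda x_2}\big)\be_1\Big),\qquad
  Z_t=\int_0^tU(t-r)\,e^{2\pi\ii\lambda W^2_r}\,dr .
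\end{equation}
Since $|Z_t|\le a$, differentiating in $x$ gives \eqref{e:pulse:lip}.

Now put $Z=Z_\tau$ and $\mathcal J(r)=\int_0^1e^{-2\pi\ii r\sin2\pi\theta}\,d\theta$. Take
$f=\chi_k$ in \eqref{e:FK}, multiply by $\chi_{-k}(x)$ and integrate in $x$. This gives
$\sigma(k)=\E\big[\chi_k(W_\tau)\,\mathcal J(k_1|Z|)\big]$. As $W^1$ is independent of
$(W^2,Z)$,
\begin{equation}\label{e:bessel}
  |\sigma(k)|\le e^{-4\pi^2\kappa\tau k_1^2}\,\E\big|\mathcal J(k_1|Z|)\big| .
\end{equation}
If $a=0$ we are done, so let $a>0$. The Bessel function $\mathcal J(r)=J_0(2\pi r)$ equals
$1-\pi^2r^2+O(r^4)$ near zero, has modulus less than one for $r\ne0$, and vanishes at infinity.
Therefore $|\mathcal J(r)|\le1-c\min(1,r^2)$. Using $|Z|\le a$ again, we get
\begin{equation}\label{e:bessel2}
  \E\big|\mathcal J(k_1|Z|)\big|\le1-c\min(1,a^2k_1^2)\,\frac{\E|Z|^2}{a^2}.
\end{equation}
To bound $\E|Z|^2$ from below, cut $[0,\tau]$ into $L=\lceil\kappa\tau\lambda^2\rceil$ equal
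intervals $I_l$. Keeping only the squares $I_l\times I_l$ and applying Cauchy--Schwarz, we find
\[
  \E|Z|^2=\int_0^\tau\!\!\int_0^\tau U(r)U(r')\,e^{-4\pi^2\kappa\lambda^2|r-r'|}\,dr\,dr'
  \ge e^{-4\pi^2}\sum_{l=1}^L\Big(\int_{I_l}U\Big)^2\ge\frac{e^{-4\pi^2}a^2}{1+\kappa\tau\lambda^2}.
\]
With \eqref{e:bessel}, \eqref{e:bessel2} and $1-y\le e^{-y}$, this proves \eqref{e:pulse:symbol}.
\end{proof}

\section{Homogenization of the blocks}\label{s:hom}

\subsection{Notations of this section}
In Sections \ref{s:hom} and \ref{s:holder} we fix integers $1\le n\le m$ and consider
\eqref{e:ade} with the smooth field $u_m$ and the diffusivity $\kappa=\nu_n$. \emph{No constant
depends on $n$ or $m$.}

Let $P_q$ be the solution operator across a $q$-block, which is well defined by (F1). Let $S_{q,i}$
be the solution operator across a pulse of level $q$ and direction $i$, and let $\sigma_{q,i}$ be
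the symbol of $\overline S_{q,i}$. Lemma \ref{l:pulse} applies to $S_{q,i}$ with
$\lambda=\lambda_q$ and $\tau=\tau_q$, where $a=a_q$ if $q\le m$ and $a=0$ if $q>m$. By
\eqref{e:pattern},
\begin{equation}\label{e:Prec}
  P_{q-1}=\big((P_qS_{q,2}P_q)(P_qS_{q,1}P_q)\big)^{N_q}.
\end{equation}
For $q\ge m$, the operator $P_q=e^{\kappa\tau_q\Delta}$ is a multiplier, and we set $K_q=P_q$. For
$q=m,m-1,\dots,2$ we define
\begin{equation}\label{e:Krec}
  K_{q-1}=\big((K_q\overline S_{q,2}K_q)(K_q\overline S_{q,1}K_q)\big)^{N_q}.
\end{equation}
This identity also holds for $q>m$, where it coincides with \eqref{e:Prec}. All the $K_q$ are
multipliers and contractions, and \eqref{e:Krec} shows that
\begin{equation}\label{e:Kfactors}
  |\widehat K_q|\le|\widehat K_{q+1}|,\qquad
  |\widehat K_q|\le|\sigma_{q+1,i}|^{N_{q+1}}\qquad(q\ge1,\ i=1,2).
\end{equation}

\subsection{Main results of this section}

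\begin{proposition}\label{p:hom}
For all $q\ge1$ and $k\in\Z^2$,
\begin{align}
  |\widehat K_q(k)|&\le\exp\big(-cq^3\min(1,|k|^2/\lambda_q^2)\big),\label{e:symbol}\\
  r_q:=\sum_{|k|>\lambda_q/8}|\widehat K_q(k)|&\le Ce^{-cq^3},\label{e:tail}\\
  d_q:=\|P_q-K_q\|&\le C\tau_qe^{-cq^3}.\label{e:close}
\end{align}
\end{proposition}

Only the following two consequences are used later.

\begin{corollary}\label{c:hom}
\textup{(a)} There is $q_0$, independent of $n$ and $m$, such that
$\|P_qf\|_{L^2}\le(1-\lambda_q^{-2})\|f\|_{L^2}$ for all $q\ge q_0$ and all zero-mean $f\in L^2$.

\textup{(b)} Let $q\ge1$, $1\le M\le M_q$ and $f\in C(\T^2)$. Then $P_q^Mf=g+z$, where $g$ has
degree at most $\lambda_q/(8\sqrt M)$ and $\|z\|_\infty\le Ce^{-cq^3}\|f\|_\infty$.
\end{corollary}

\subsection{Proof of Proposition \ref{p:hom}}

\begin{step}[The symbol]
Choose $i$ with $|k_i|=|k|$. We combine \eqref{e:Kfactors} with \eqref{e:pulse:symbol}.

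If $q\ge n$, molecular diffusion suffices. Indeed $N_{q+1}\tau_{q+1}=\tau_q/6$, and
$\nu_n\ge c\nu_q$ by \eqref{e:monotone}. Thus
\[
  |\widehat K_q(k)|\le\exp\big(-c\,\nu_q\tau_q|k|^2\big)=\exp\big(-cq^3|k|^2/\lambda_q^2\big).
\]

If $q<n$, the pulses of level $q+1\le m$ are present in $u_m$. By \eqref{e:monotone} we have
$1+\nu_n\tau_{q+1}\lambda_{q+1}^2\le C(q+1)^3$, so
\[
  |\widehat K_q(k)|\le\exp\Big(-\frac c{(q+1)^3}\min\big(N_{q+1},\,N_{q+1}a_{q+1}^2|k|^2\big)\Big).
\]
Since $N_{q+1}\ge c(q+1)^6$ and $N_{q+1}a_{q+1}^2=(q+1)^6/\lambda_q^2$, we obtain
\eqref{e:symbol}.
\end{step}

\begin{step}[The tail]
For $j\ge q$, the shell $\lambda_j/8<|k|\le\lambda_{j+1}/8$ contains at most $\lambda_{j+1}^2$
lattice points. On it, $|\widehat K_q|\le|\widehat K_j|\le e^{-cj^3}$ by \eqref{e:Kfactors} and
\eqref{e:symbol}. Hence $r_q\le\sum_{j\ge q}\lambda_{j+1}^2e^{-cj^3}$, which gives \eqref{e:tail}.
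\end{step}

\begin{step}[The error]
Let $q\ge2$. Write $K=K_q$, $E=S_{q,i}-\overline S_{q,i}$ and $R=K-\Pi_{\lambda_q/8}K$. Then
$\|K\|\le1$, $\|E\|\le2$ and $\|R\|\le r_q\le C$. Multipliers commute, so \eqref{e:pulse:diag}
gives $(K-R)E(K-R)=0$. Consequently
\[
  \|KEK\|=\|KER+RE(K-R)\|\le Cr_q ,
\]
and therefore
\[
  \|P_qS_{q,i}P_q-K_q\overline S_{q,i}K_q\|\le2d_q+Cr_q .
\]
Both \eqref{e:Prec} and \eqref{e:Krec} are products of $2N_q$ contractions of these two forms.
Exchanging the factors one at a time yields $d_{q-1}\le2N_q(2d_q+Cr_q)$. As $\tau_{q-1}=6N_q\tau_q$,
this implies
\[
  \frac{d_{q-1}}{\tau_{q-1}}\le\frac{d_q}{\tau_q}+C\,\frac{r_q}{\tau_q}.
\]
Since $d_q=0$ for $q\ge m$, summation gives $d_q/\tau_q\le C\sum_{j>q}r_j/\tau_j$. Now
\eqref{e:close} follows from \eqref{e:tail} and $\tau_j^{-1}\le C\lambda_j$. \qed
\end{step}

\subsection{Proof of Corollary \ref{c:hom}}
(a) By \eqref{e:symbol} and \eqref{e:close}, the norm of $P_q$ on zero-mean functions in $L^2$ is
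at most $\exp(-cq^3\lambda_q^{-2})+Ce^{-cq^3}$. For large $q$ this is at most $1-\lambda_q^{-2}$.

(b) Put $D=\lambda_q/(8\sqrt M)$ and $g=\Pi_DK_q^Mf$. We have
$\|P_q^M-K_q^M\|\le M_qd_q\le Ce^{-cq^3}$. The set $D<|k|\le\lambda_q/8$ contains at most
$\lambda_q^2$ lattice points, and on it $|\widehat K_q|^M\le e^{-cq^3}$ by \eqref{e:symbol}. Thus
\[
  \|K_q^M-\Pi_DK_q^M\|\le\sum_{|k|>D}|\widehat K_q(k)|^M\le\lambda_q^2e^{-cq^3}+r_q .
\]
Together with \eqref{e:tail}, these two bounds give the estimate for $z=P_q^Mf-g$. \qed

\section{H\"older estimates}\label{s:holder}

\subsection{Main results of this section}
We keep the field $u_m$ and the diffusivity $\nu_n$. Let $\rho$ solve \eqref{e:ade} with a
continuous datum. For $f\in C(\T^2)$ define
\[
  \omega(f,h)=\|\mathcal T_hf-f\|_\infty,\qquad
  [f]_q=\lambda_q\max_{i=1,2}\omega(f,\be_i/\lambda_q).
\]
Note that $\omega(f,h)$ is even and subadditive in $h$. Also $[f]_q\le\|\nabla f\|_\infty$ and
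$[f]_q\le2\lambda_q\|f\|_\infty$.

\begin{proposition}\label{p:lattice}
For all $q\ge1$,
\[
  L_q:=\sup_{2^{1-q}\le t\le1}[\rho(t)]_q\le C\lambda_q^\gamma\|\rho_\ini\|_\infty .
\]
\end{proposition}

\begin{corollary}\label{c:holder}
For all $t\in[0,1]$ we have $\|\rho(t)\|_{C^{\alpha_0}}\le C\|\rho_\ini\|_{C^{\alpha_0}}$.
\end{corollary}

The proofs use two elementary facts.

\begin{lemma}\label{l:differences}
\textup{(a)} Suppose that $w_j=0$ on $[s,t]$ for all $j<q$. Then every solution $f$ on $[s,t]$
satisfies $\omega(f(t),h)\le\omega(f(s),h)$ for $h\in\lambda_q^{-1}\Z^2$. In particular
$[f(t)]_q\le[f(s)]_q$.

\textup{(b)} If $g$ has degree at most $\lambda_q/8$, then $\|\nabla g\|_\infty\le2[g]_q$.
\end{lemma}

\begin{proof}
(a) The field is invariant under $\mathcal T_h$ on $[s,t]$. So $\mathcal T_hf-f$ is a solution, and
the maximum principle applies.

(b) By Taylor's formula and \eqref{e:bernstein},
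\[
  \|\partial_ig\|_\infty\le[g]_q+\frac1{2\lambda_q}\|\partial_i^2g\|_\infty
  \le[g]_q+\frac\pi8\|\partial_ig\|_\infty . \qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{p:lattice}}
Normalize so that $\|\rho_\ini\|_\infty=1$. Then $\|\rho(t)\|_\infty\le1$ and $L_q\le2\lambda_q$.
To estimate $L_{q+1}$, we bound $[\rho(t)]_{q+1}$ for $t\in[2^{-q},1]$.

\begin{step}[Times $t\in J_q$]
We have $\rho(2^{-q})=P_{q+1}^{M_{q+1}}\rho(2^{-q-1})$. Decompose this function as $g+z$ by
Corollary \ref{c:hom}(b), and note that $\|g\|_\infty\le C$. By (F1), Lemma
\ref{l:differences}(a) and \eqref{e:bernstein},
\[
  [\rho(t)]_{q+1}\le[\rho(2^{-q})]_{q+1}\le\|\nabla g\|_\infty+2\lambda_{q+1}\|z\|_\infty
  \le C\lambda_{q+1}M_{q+1}^{-1/2}+C\le C\lambda_{q+1}^\gamma .
\]
The last inequality holds because $\lambda_qM_q^{-1/2}=\lambda_q^{(1+\beta)/2+o(1)}$ and
$\gamma>(1+\beta)/2$.
\end{step}

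\begin{step}[Times $t\ge2^{1-q}$]
Let $s$ be the last right endpoint of a $q$-block with $s\le t$. Then $s\ge2^{1-q}$, so
$[\rho(s)]_q\le L_q$. Corollary \ref{c:hom}(b) with $M=1$ gives $\rho(s)=g+z$, where $g$ has degree
at most $\lambda_q/8$ and $\|z\|_\infty\le Ce^{-cq^3}$. By Lemma \ref{l:differences}(b),
\[
  \|\nabla g\|_\infty\le2[g]_q\le2L_q+4\lambda_q\|z\|_\infty .
\]
By (F2) there is $s'\in[s,t]$ such that $[s,s']$ is an initial part of a pulse of level at most
$q$, and $[s',t]$ lies in a $q$-block. Either interval may be a single point.

Let $f$ be the solution with $f(s)=g$. We use (F1) and Lemma \ref{l:differences}(a) on $[s',t]$,
and then \eqref{e:pulse:lip} and \eqref{e:Aq} on $[s,s']$, to get
\[
  [f(t)]_{q+1}\le[f(s')]_{q+1}\le\|\nabla f(s')\|_\infty\le A_q\|\nabla g\|_\infty .
\]
The maximum principle gives $\|\rho(t)-f(t)\|_\infty\le\|z\|_\infty$. Hence
\[
  [\rho(t)]_{q+1}\le2A_qL_q+(4A_q\lambda_q+2\lambda_{q+1})\|z\|_\infty\le2A_qL_q+C .
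\]
\end{step}

\begin{step}[Iteration]
We have shown that $L_{q+1}\le2A_qL_q+C\lambda_{q+1}^\gamma$, that is,
\[
  \frac{L_{q+1}}{\lambda_{q+1}^\gamma}\le8q^3\,2^{(1+\beta)q-(2q+1)\gamma}\,
  \frac{L_q}{\lambda_q^\gamma}+C .
\]
Since $2\gamma>1+\beta$, the coefficient is at most $1/2$ for all $q$ beyond an index that depends
only on $\beta$ and $\gamma$. Up to that index we use $L_q\le2\lambda_q$. Thus
$L_q/\lambda_q^\gamma\le C$ for all $q$. \qed
\end{step}

\subsection{Proof of Corollary \ref{c:holder}}
The case $t=0$ is trivial, so let $t\in J_p$. Given $h\in\R^2$, let $h_q\in\lambda_q^{-1}\Z^2$ be
obtained by rounding each coordinate of $h$ towards zero. Then $|h_q|\le|h|$ and $h_q\to h$.
Moreover $h_q-h_{q-1}\in\lambda_q^{-1}\Z^2$, and
\[
  |h_q-h_{q-1}|\le\min(|h|,\lambda_{q-1}^{-1})\le|h|^{\alpha_0}\lambda_{q-1}^{\alpha_0-1}.
\]
Since $t\le2^{1-p}$, property (F1) and Lemma \ref{l:differences}(a) give
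\[
  \omega(\rho(t),h_p)\le\omega(\rho_\ini,h_p)\le C|h|^{\alpha_0}\|\rho_\ini\|_{C^{\alpha_0}} .
\]
For $q>p$ we have $t\ge2^{1-q}$. Splitting $h_q-h_{q-1}$ into steps $\pm\be_i/\lambda_q$ and using
Proposition \ref{p:lattice}, we find
\[
  \omega(\rho(t),h_q-h_{q-1})\le2|h_q-h_{q-1}|\,L_q
  \le C|h|^{\alpha_0}\lambda_{q-1}^{\alpha_0-1}\lambda_q^\gamma\,\|\rho_\ini\|_\infty .
\]
The series $\sum_q\lambda_{q-1}^{\alpha_0-1}\lambda_q^\gamma$ converges by \eqref{e:exponents} and
\eqref{e:asymptotics}. As $\rho(t)$ is continuous, adding these bounds yields
$\omega(\rho(t),h)\le C|h|^{\alpha_0}\|\rho_\ini\|_{C^{\alpha_0}}$. Together with
$\|\rho(t)\|_\infty\le\|\rho_\ini\|_\infty$, this is the claim. \qed

\section{Proof of the main result}

\subsection{The velocity field}
We take the field $u$ of Section \ref{ss:construction}. By \eqref{e:uHolder} it is divergence-free
and belongs to $C^{\beta_0}(\T^2\times[0,1])$. Let $\rho^n$ and $\rho^{n,m}$ solve \eqref{e:ade}
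with diffusivity $\nu_n$, datum $\rho_\ini\in L^2$, and fields $u$ and $u_m$ respectively. The
difference $\theta=\rho^{n,m}-\rho^n$ vanishes initially and satisfies
\[
  \partial_t\theta+u\cdot\nabla\theta-\nu_n\Delta\theta=\divr\big((u-u_m)\rho^{n,m}\big).
\]
Testing with $\theta$ and using Young's inequality, we obtain for each fixed $n$
\begin{equation}\label{e:stability}
  \sup_{t\in[0,1]}\|\rho^{n,m}(t)-\rho^n(t)\|_{L^2}^2
  \le\frac C{\nu_n}\|u-u_m\|_\infty^2\|\rho_\ini\|_{L^2}^2\longrightarrow0
  \qquad\text{as }m\to\infty .
\end{equation}

\subsection{Proof of \eqref{e:main:hold} in Theorem \ref{t:main}}
Corollary \ref{c:holder} bounds $\rho^{n,m}(t)$ in $C^{\alpha_0}$ uniformly in $t$ and in
$m\ge n$. By \eqref{e:stability} and the Arzel\`a--Ascoli theorem the bound passes to the limit
$m\to\infty$:
\begin{equation}\label{e:final:hold}
  \sup_{n\ge1}\sup_{t\in[0,1]}\|\rho^n(t)\|_{C^{\alpha_0}}\le C\|\rho_\ini\|_{C^{\alpha_0}} .
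\end{equation}
The sequence $\kappa_q$ chosen below is a subsequence of $\nu_n$, so this proves
\eqref{e:main:hold}.

\subsection{Proof of \eqref{e:main:diss} in Theorem \ref{t:main}}

\begin{step}[The lower bound]
Given $T\in(0,1]$, fix $p\ge q_0$ with $2^{1-p}\le T$. Then $[0,T]$ contains a $p$-block. Let
$\rho_\ini$ have zero mean. The mean is conserved and the $L^2$ norm does not increase, so
Corollary \ref{c:hom}(a) gives
\[
  \|\rho^{n,m}(T)\|_{L^2}\le(1-\lambda_p^{-2})\|\rho_\ini\|_{L^2}\qquad\text{for all }m\ge n .
\]
By \eqref{e:stability} the same bound holds for $\rho^n(T)$. Then \eqref{e:energy} yields
\begin{equation}\label{e:final:diss}
  \nu_n\int_0^T\|\nabla\rho^n\|_{L^2}^2\,dt\ge\frac1{2\lambda_p^2}\|\rho_\ini\|_{L^2}^2
  \qquad\text{for all }n\ge1 .
\end{equation}
\end{step}

\begin{step}[Existence of the limit]
Consider first $\rho_\ini=\chi_k$. By \eqref{e:final:hold}, all the functions $\rho^n(t)$ lie in
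one compact subset of $L^2$. By the equation, each Fourier coefficient of $\rho^n$ is Lipschitz in
time, uniformly in $n$. Hence $\{\rho^n\}_n$ is relatively compact in $C([0,1];L^2)$.

A diagonal argument over $k\in\Z^2$ gives a single subsequence $n_q$ along which the solutions
converge in $C([0,1];L^2)$ for every datum $\chi_k$. The solution operators are linear and have
norm at most one on $L^2$. The convergence therefore extends to every $\rho_\ini\in L^2$.

Discarding finitely many terms, we may assume that $\kappa_q:=\nu_{n_q}$ decreases strictly to
zero. By \eqref{e:energy}, the limit in \eqref{e:main:diss} exists for every $T$ and every datum.
By \eqref{e:final:diss}, the inequality \eqref{e:main:diss} holds with $c_0=\frac12\lambda_p^{-2}$.
\end{step}

This finishes the proof of Theorem \ref{t:main}. \qed

\end{document}
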